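\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\one}{\mathbf 1}
\newcommand{\tO}{\tilde O}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\Solve}{\textsc{Solve}}
\newcommand{\Repair}{\textsc{Repair}}

\title{A Faster Strongly Polynomial Algorithm for\\ General Linear Arrow-Debreu Markets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that computes an exact equilibrium of a linear Arrow-Debreu market with $n$ agents, $m$ goods and arbitrary endowments. It uses an expected number of $(n+m)^{3.5+o(1)}$ arithmetic operations, whatever the utilities and endowments are, and all numbers have polynomial length. Chaudhury and Mehlhorn need $O((n+m)^6\log(nmUW))$ operations, where $U$ and $W$ bound the utilities and the endowments. The strongly polynomial algorithm of Garg and V\'egh needs $O(n^{10}\log^2 n)$ operations when every agent owns one good. Our algorithm identifies equality edges of an equilibrium by solving randomly sampled submarkets, and it charges the size of the samples to the number of edges identified.
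\end{abstract}

\section{Introduction}

A linear Arrow-Debreu market consists of agents $b_1,\dots,b_n$ and divisible goods $g_1,\dots,g_m$. Agent $b_i$ brings $w_{ij}$ units of $g_j$ and values one unit of it at $u_{ij}$. These numbers are nonnegative integers, bounded by $W$ and $U$ respectively. We write $N=n+m$. Positive prices $p$ and a nonnegative money flow $f$ form an \emph{equilibrium} if
\begin{enumerate}
\item[a)] $\sum_i f_{ij}=\sum_i w_{ij}p_j$ for every good $g_j$, \hfill (the market clears)
\item[b)] $\sum_j f_{ij}=\sum_j w_{ij}p_j$ for every agent $b_i$, \hfill (spending equals income)
\item[c)] $f_{ij}>0$ only if $j$ maximizes $u_{ij}/p_j$. \hfill (purchases are optimal)
\end{enumerate}
Draw an arc from $b_i$ to $g_j$ if $u_{ij}>0$, and from $g_j$ to $b_i$ if $w_{ij}>0$. We assume that this digraph is strongly connected. This is the irreducibility assumption of~\cite{CM}; see~\cite{Jain,DGV,DM} for the reduction to this case.

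The model is due to Walras~\cite{Walras}, and the general existence theorem to Arrow and Debreu~\cite{AD}. Eaves~\cite{Eaves} gave a finite algorithm. The first polynomial algorithms, by Jain~\cite{Jain} and Ye~\cite{Ye}, solve a convex program. Much of the later work treats the special case in which each of $n$ agents is the only owner of one good. For this case Duan and Mehlhorn~\cite{DM} found a combinatorial algorithm, which Duan, Garg and Mehlhorn~\cite{DGM} accelerated. Jiang, Lee, Song and Wong~\cite{JLSW} obtained $O(n^4\log(nU))$ arithmetic operations on dense instances with a cutting plane method. Chaudhury and Mehlhorn~\cite{CM} extended the combinatorial approach to arbitrary endowments, with $O(N^6\log(NUW))$ operations.

An algorithm is \emph{strongly polynomial} if its number of arithmetic operations and comparisons is polynomial in $N$ alone, and the length of its numbers is polynomial in the input length. Garg and V\'egh~\cite{GV} gave such an algorithm, with $O(n^{10}\log^2 n)$ operations in the special case.

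\paragraph*{Our Contribution:}
We give a strongly polynomial Las Vegas algorithm for the general problem with an expected number of $N^{3.5+o(1)}$ operations (Theorem~\ref{thm:main}). Both the utility matrix and the endowment matrix may be dense. The improvement concerns the number of arithmetic operations. Unlike the algorithms of~\cite{CM,GV}, ours is randomized and calls numerical subroutines.

As in~\cite{GV}, and earlier in~\cite{Orlin}, we compute an approximate equilibrium with exactly optimal purchases, contract the edges that carry much flow, and repeat. There can be $N$ such phases, and our method for one phase costs $N^{3+o(1)}$ on a dense market. The saving comes from a dichotomy. Suppose that $k$ edges carry significant flow at the current scale. If $k$ is large, then many contractions follow and pay for the phase. If $k$ is small, then $\tO(k)$ random submarkets with $\tO(kN)$ edges each suffice, by Clarkson's reweighting technique~\cite{Clarkson}.

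To exploit this, we need a method for one phase whose cost is proportional to the number of sampled edges, even if the endowments are dense. We use cost scaling~\cite{Tardos,GT} and skip irrelevant scales with the help of uniformly random spanning forests. We also need approximate prices to start from. We obtain them by growing small submarkets, in the spirit of Chandrasekaran's algorithm~\cite{Chandra}, and solving them by cutting planes as in~\cite{CPV}.

\section{Computing an equilibrium of the general market}

We assume that $N$ exceeds a suitable constant. The notation $\tO$ hides powers of $\log N$. We use the following known results.

\begin{fact}\label{fact}
\begin{enumerate}
\item[(a)] {\rm\cite{CKLPGS}} In a graph with $r$ arcs and integer data of $O(\log r)$ bits, a minimum-cost flow and shortest-path potentials for its residual graph can be computed in time $r^{1+o(1)}$.
\item[(b)] {\rm\cite{JLSW}} Given a separation oracle for a convex subset of $[-2,2]^k$ that contains a ball of radius $\theta$, a point of the set can be found with $O(k\log(k/\theta))$ oracle calls and $O(k^3\log(k/\theta))$ further operations.
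\item[(c)] {\rm\cite{CKPPRSV}} Let $(Lx)_v=\sum_{e=(v,u)}c_ex_v-\sum_{e=(u,v)}c_ex_u$ be the Laplacian of an Eulerian digraph with $\nu$ nodes, $\ell$ arcs and weights $c_e>0$. In time $\tO(\ell)$ one can compute an Eulerian Laplacian $\tilde L$ with $\tO(\nu)$ arcs such that $|x^T(L-\tilde L)y|\le\frac14\sqrt{x^TLx\cdot y^TLy}$ for all $x,y$.
\item[(d)] {\rm\cite{ALOVV}} A spanning tree of a graph with $r$ edges can be sampled in time $\tO(r)$, with polynomially small variation distance from the uniform distribution.
\end{enumerate}
\end{fact}

These algorithms are randomized. We make their failure probability $N^{-c}$ for a large constant $c$, and all statements about our subroutines hold with such high probability. We apply Fact~\ref{fact} only to numbers of $\tO(1)$ bits. Rounding a number of magnitude $2^{\tO(1)}$ to this format takes $\tO(1)$ operations by binary search.

\subsection{The Algorithm}

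Algorithm~\ref{alg} works on price networks, a generalization of markets that is closed under contraction. We fix $P=N^{20}$ and $\eta=P^{-3}$.

\paragraph*{Price Networks:}
A price network has nodes $V$, \emph{endowment arcs} $A$ with weights $w_e>0$, and \emph{purchase arcs} $D$ with gains $\gamma_e>0$. For a positive vector $p$ on $V$ and an arc $e=(u,v)$, let
\[
a_e(p)=w_ep_u\quad(e\in A),\qquad \sigma_e(p)=\frac{p_v}{\gamma_ep_u}-1\quad(e\in D).
\]
An endowment arc always carries $a_e(p)$ units of money. A purchase arc is \emph{satisfied} if its slack $\sigma_e(p)$ is nonnegative, and \emph{tight} if its slack is zero. The vector $p$ is \emph{feasible} if it satisfies all purchase arcs. The gain of a path is the product of the gains of its arcs.

\paragraph*{Surpluses and Solutions:}
A \emph{flow} is a nonnegative vector $f$ on $D$. The surplus $z_v(p,f)$ is the money entering $v$ minus the money leaving it, over both kinds of arcs. Surpluses sum to zero. We write
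\[
\norm z=\max_{S\subseteq V}z(S)=\tfrac12\textstyle\sum_v|z_v|,\qquad Z(p)=\norm{z(p,0)}.
\]
The pair $(p,f)$ is \emph{$\varepsilon$-tight} if all slacks are at least $-\varepsilon$ and all arcs with flow have slack at most $\varepsilon$. It is a \emph{$\delta$-solution} if it is $0$-tight and $\norm z\le\delta$. An \emph{equilibrium} is a $0$-solution, or its vector $p$. A pair is \emph{sharp} if it is a $(Z(p)/N^5)$-solution.

The market is the network with purchase arcs $(b_i,g_j)$ of gain $u_{ij}$ and endowment arcs $(g_j,b_i)$ of weight $w_{ij}$. An equilibrium of this network satisfies a)--c).

\paragraph*{Merging:}
To merge $u$ and $v$ at the ratio $r$, substitute $p_v=rp_u$, identify the two nodes and delete loops. Parallel endowment arcs are added up, and among parallel purchase arcs the one with the largest gain is kept. We only use ratios that occur in a feasible vector. So the network stays strongly connected and keeps a feasible vector, and its feasible vectors expand to feasible vectors of the original network.

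\paragraph*{Hub Arcs:}
Fix a node $o$, and scale vectors so that $p_o=1$. The algorithm first computes a vector $\hat p$ within a factor $1+\eta/3$ of some equilibrium $p^*$. This $p^*$ is unknown and is fixed from then on. For every $v\ne o$ we add purchase arcs $(o,v)$ and $(v,o)$ that express
\[
\hat p_vp_o/(1+\eta/3)\le p_v\le(1+\eta/3)\hat p_vp_o .
\]
Then $p^*$ is still an equilibrium. If a vector satisfies these \emph{hub arcs}, then it is within a factor $1+\eta$ of $p^*$ and every hub arc has slack at most $\eta$. All later merges use the ratios of $p^*$ and preserve these properties.

\paragraph*{Covers:}
A \emph{$k$-cover} is a list of vectors such that each purchase arc is violated by at most a $1/(4k)$ fraction of them. A random member of the list satisfies any given $k$ arcs with probability at least $3/4$. We build covers with the procedure $\Solve(D')$, which returns an accurate solution for a subset $D'$ of the purchase arcs. The procedure $\Repair$ tries to turn such a solution into a sharp pair for the whole network.

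\begin{algorithm}[t]
\caption{Equilibrium prices of a general linear Arrow-Debreu market}\label{alg}
\begin{algorithmic}[1]
\State Compute $\hat p$ and add the hub arcs.
\Loop\Comment{one phase}
 \For{$k=1,2,4,\dots$, as long as $k\le\sqrt N$ and no sharp pair is found}
  \State Compute a $k$-cover whose members are outputs of \Solve.
  \State Apply \Repair\ to $\Theta(\log N)$ random members.
 \EndFor
 \State Let $(p,f)$ be the sharp pair found, or else $\Solve(D)$.
 \State \textbf{if} $Z(p)=0$ \textbf{then return} $p$.
 \State Merge the ends of every arc with $f_e>\norm{z(p,f)}$, at their ratio in $p$.
 \State In the resulting network, merge every directed cycle of arcs that are tight at $p$.
\EndLoop
\end{algorithmic}
\end{algorithm}

\subsection{Analysis of the Algorithm}

\subsubsection{Comparing Two Price Vectors}

Consider pairs $(p,f)$ and $(p',f')$ with surpluses $z$ and $z'$, and let $\lambda_v=p'_v/p_v$. Directly from the definitions,
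\begin{equation}\label{eq:scale}
z_v(p',0)=\lambda_vz_v(p,0)+\sum_{e=(u,v)\in A}a_e(p)(\lambda_u-\lambda_v).
\end{equation}
A \emph{gap} of $\lambda$ is a pair of consecutive values $t_0<t_1$. Its \emph{width} is $t_1/t_0$ and its \emph{upper set} is $S=\{v:\lambda_v\ge t_1\}$. Let $\partial S$ be the set of endowment arcs with exactly one end in $S$. The next lemma is a quantitative form of the level-set argument that reveals edges in~\cite{GV}.

\begin{lemma}\label{lem:cut}
Let $S$ be the upper set of a gap and let $t\in[t_0,t_1]$. If $f$ uses no arc leaving $S$ and $f'$ uses no arc entering $S$, then
\[
f'(\text{out of }S)+t\,f(\text{into }S)+\sum_{e=(u,v)\in\partial S}a_e(p)\,|\lambda_u-t|=t\,z(S)-z'(S).
\]
The hypothesis holds if both pairs are $\varepsilon$-tight, $\varepsilon\le1/3$, and the width exceeds $1+3\varepsilon$.
\end{lemma}
\begin{proof}
An endowment arc entering $S$ contributes $a_e(p)(t-\lambda_u)$ to the right side, and one leaving $S$ contributes $a_e(p)(\lambda_u-t)$. The purchase arcs contribute the first two terms. The last claim follows from $1+\sigma_e(p')=(1+\sigma_e(p))\lambda_v/\lambda_u$.
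\end{proof}

\begin{lemma}\label{lem:close}
Let $\norm z,\norm{z'}\le\delta$ and $1/2\le\lambda\le2$. Suppose that the arcs used by $f$ are tight at $p$ and satisfied by $p'$, and that the arcs used by $f'$ are tight at $p'$ and satisfied by $p$. Then:
\begin{enumerate}
\item[(a)] $a_e(p)|\lambda_u-\lambda_v|\le3\delta$ for all $e=(u,v)\in A$, and $Z(p')\le2Z(p)+O(N^2\delta)$.
\item[(b)] Every arc with $f'_e>3\delta$ is tight at $p$. If $z=0$, then $f'_e>\norm{z'}$ suffices.
\end{enumerate}
\end{lemma}
\begin{proof}
Lemma~\ref{lem:cut} applies to every gap, and its right side is at most $3\delta$. For (a), take $t=\lambda_v$ and the gap next to $\lambda_v$ in the direction of $\lambda_u$; then use~\eqref{eq:scale}. An arc as in (b) can neither enter nor leave an upper set, so $\lambda_u=\lambda_v$.
\end{proof}

\begin{lemma}\label{lem:exist}
A strongly connected price network with a feasible vector has an equilibrium. In every equilibrium of the input network, all price ratios are at most $(NUW)^{O(N)}$.
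\end{lemma}
\begin{proof}
For large $R$, consider the polytope of all $y\in[0,R]^V$ for which $p=e^y$ is feasible. By the Hartman--Stampacchia theorem~\cite{HS}, it has a point whose normal cone contains $z(p,0)$. This gives a flow $f$ on tight arcs such that $z_v(p,f)>0$ only if $y_v=R$, and $z_v(p,f)<0$ only if $y_v=0$.

If $z\ne0$, both cases occur. Then $p$ has a gap of width at least $e^{R/N}$ whose upper set has $z(S)\ge0$. At such a wide gap no purchase arc leaves $S$, and no entering purchase arc is tight. So an endowment arc leaves $S$. It carries more money than all entering arcs together, a contradiction. In an equilibrium of the input, the same contradiction arises at width $(NUW)^{O(1)}$.
\end{proof}

\begin{lemma}\label{lem:merge}
Merge $h$ pairs of nodes, each at a ratio within a factor $\beta\ge1$ of its ratio in an equilibrium $(p,f)$. Then every equilibrium $p'$ of the merged network is within a factor $\beta^h$ of an equilibrium of the unmerged network.
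\end{lemma}
\begin{proof}
Call a gap of $\lambda=p'/p$ \emph{separating} if it separates a merged pair. The product of the widths of these gaps is at most $\beta^h$. At every other gap $z(S)=z'(S)=0$. By Lemma~\ref{lem:cut}, such a gap is crossed by no endowment arc and by no arc used by $f$.

Obtain $\mu$ from $\lambda$ by shrinking the separating gaps to width one, keeping the smallest value and all other widths. Then $\mu$ is constant along all arcs that carry money in $(p,f)$, so scaling $p$ and $f$ by $\mu$ keeps all surpluses zero. The vector $\mu p$ is feasible because $\mu_v/\mu_u\ge\min(1,\lambda_v/\lambda_u)$ for all $u,v$.
\end{proof}

\subsubsection{Computing the Approximate Prices}\label{sec:rough}

We find $\hat p$ by merging nodes at approximately correct ratios until no endowment arc is left. At that point every feasible vector is an equilibrium. These merges are undone once $\hat p$ is known.

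We maintain the largest gain $\Gamma_{uv}$ of a purchase path from $u$ to $v$, with $\Gamma_{vv}=1$ and $\Gamma_{uv}=0$ if there is no path. This costs $O(N^2)$ per merge. In this subsection we treat such paths as arcs, which does not change the equilibrium prices. Let $w_v$ be the total weight of the endowment arcs leaving $v$. While endowment arcs remain, every node $u$ has $\Gamma_{uv}w_v>0$ for some $v$, by strong connectivity.

Let $\xi=N^{-64}$. A \emph{rough solution} is a feasible vector $p$ with a flow on arcs of slack at most $\xi$. An endowment arc is \emph{heavy} in it if $a_e(p)>2\norm z/\xi$, and the ends of a heavy arc are \emph{heavy nodes}. The \emph{load} of a node is the sum of $a_e(p)$ over its incident endowment arcs.

\begin{lemma}\label{lem:heavy}
The price ratio of the ends of a heavy arc is within a factor $(1+\xi)^N$ of their ratio in any equilibrium.
\end{lemma}
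\begin{proof}
Take the equilibrium as the first pair and the rough solution as the second. Both vectors are feasible, so Lemma~\ref{lem:cut} applies to every gap of width more than $1+\xi$. Suppose a heavy arc crosses such a gap, and let $t$ be the end of the gap farther from its tail. Then its term exceeds $\xi/2$ times its money in the rough solution, which is more than the right side.
\end{proof}

\begin{lemma}\label{lem:small}
Consider a network with $k\le N$ nodes, transitively closed gains $\Gamma$ and a feasible vector, in which every $u$ has $\Gamma_{uv}w_v>0$ for some $v$. Endowment loops are allowed. If $\log(1/\zeta)=\tO(1)$, then $\tO(k^3)$ operations give a feasible $p$ with $\sum_vw_vp_v=1$ and a flow on arcs of slack at most $\zeta$ with $\norm z\le\zeta$.
\end{lemma}
\begin{proof}
Let $\theta=\zeta/N$ and $Y=\{j:w_j>0\}$. Given positive values $x_j$ for $j\in Y$, let each node $h$ split its income among the $j\in Y$ in proportion to $(\Gamma_{hj}w_j/x_j)^{1/\theta^2}$. Define a stochastic matrix $M(x)$ on $Y$ as follows. With probability $\theta$, go to a uniformly random node of $Y$. Otherwise follow an outgoing endowment arc, chosen by weight, and then follow the split of its head. Let $g(x)=M(x)^Tx-x$. By Brouwer's theorem, some probability vector $x^\circ\ge\theta/k$ has $g(x^\circ)=0$.

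Let $x\in[\theta/2k,2]^Y$, and let $S$ be the upper set of a gap of $\lambda=x/x^\circ$. No node spends a larger share on $S$ at $x$ than at $x^\circ$. At $x^\circ$, the same amount enters and leaves $S$, and this amount is at least $(\theta/k)^2$. Hence $g(S)\le(t_0-t_1)(\theta/k)^2$. Summation by parts gives
\[
\sum_jg_j\frac{x_j^\circ}{x_j}=\sum_{\text{gaps}}g(S)\Bigl(\frac1{t_1}-\frac1{t_0}\Bigr)\ge\frac{\theta^2}{k^2}\sum_{\text{gaps}}\frac{(t_1-t_0)^2}{t_0t_1}.
\]
If $\norm g_1>\theta\norm x_1$, then $\max\lambda/\min\lambda>1+\theta^4$, so this sum is at least $\theta^{O(1)}$. In that case the half-space $\{x':\sum_jg_jx'_j/x_j>0\}$ excludes $x$ and contains a fixed ball of radius $\theta^{O(1)}$ around $x^\circ$. Apply Fact~\ref{fact}(b) to this ball. It yields a point with $\norm g_1\le\theta\norm x_1$. Because of the margin, it suffices to evaluate $g$ to $\tO(1)$ bits, which takes $\tO(k^2)$ operations.

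Scale $x$ to sum one and put $p_h=\min_jx_j/(\Gamma_{hj}w_j)$. This vector is feasible, and $w_jp_j\le x_j$. As the flow, take the spending at $x$, omitting the pairs $(h,j)$ that miss the minimum by a factor more than $1+\theta$. This omits $O(\theta)$ money. If $j$ receives flow from $h$, then $x_j\le(1+\theta)\Gamma_{hj}w_jp_h\le(1+\theta)w_jp_j$. The nodes of $Y$ that receive nothing have total value $O(\theta)$. So $\sum_j|x_j-w_jp_j|=O(\theta)$ and $\norm z=O(\theta)$. Rescaling finishes the proof.
\end{proof}

Applying Lemma~\ref{lem:small} to the whole network before each merge would cost $\tO(N^4)$ in total. We therefore first look for heavy arcs in small subnetworks.

\paragraph*{Explorations:}
An exploration has a start node $s$ with $w_s>0$, a precision $\kappa\le\xi$, and a growing set $X$. Initially $X$ consists of all $v$ with $\Gamma_{sv}w_v>\kappa w_s$. The exploration gives up if some $\Gamma_{sv}w_v>8w_s$. Let $c_v=8$ for $v\in X$ and $c_v=\kappa$ otherwise. One step of the exploration does the following.
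\begin{enumerate}
\item For each $v\ne s$ with $w_v>0$, add a \emph{cap arc} $(v,s)$ expressing $w_vp_v\le c_vw_sp_s$. No cycle has gain above one, by the choice of $X$. Let $\Gamma'$ be the new path gains.
\item Apply Lemma~\ref{lem:small} with $\zeta=\kappa/8$ to the nodes $X$ and the gains $\Gamma'$. Use the endowment arcs with tails in $X$, and redirect those that leave $X$ to $s$.
\item Scale so that $w_sp_s=1$, and extend $p$ by $p_h=\min_{x\in X}p_x/\Gamma'_{hx}$. Route the flow along the paths that define $\Gamma'$, and then delete the cap arcs.
\end{enumerate}
The result is a rough solution of the current network. For $v\ne s$, let the \emph{overflow} $\omega_v$ be the deleted flow on its cap arc, plus the money on endowment arcs from $X$ to $v$ if $v\notin X$. The endowment arcs with tails outside $X$ carry at most $N\kappa$ in total. So, with $\delta=2N\kappa$,
\begin{equation}\label{eq:over}
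|z(S)-\omega(S)|\le\delta\qquad\text{whenever }s\notin S.
\end{equation}
If all overflows are at most $3\delta$, the exploration \emph{finishes}, and $\norm z=O(N^2\kappa)$. Otherwise it picks a node with a larger overflow and adds it to $X$. It gives up if this node is in $X$ already.

We have $\Gamma'_{hx}=\max\bigl(\Gamma_{hx},\,\Gamma_{sx}\max_{v\ne s}\Gamma_{hv}w_v/(c_vw_s)\bigr)$. If the numbers $\Gamma_{hv}w_v$ are presorted for each $h$, the inner maximum takes $O(|X|)$ operations. A step then costs $\tO(|X|^3+N|X|)$.

\begin{lemma}\label{lem:explore}
Let $(\bar p,\bar f)$ be a rough solution with $w_s\bar p_s=1$ and $\norm{\bar z}\le\kappa$. Then every node that the exploration $(s,\kappa)$ puts into $X$ has load at least $\kappa/4$ at $\bar p$. If also $w_v\bar p_v\le1$ for all $v$, the exploration does not give up.
\end{lemma}
\begin{proof}
Feasibility gives $w_v\bar p_v\ge\Gamma_{sv}w_v/w_s$, which settles the initialization. Now let $p$ be the result of a step and $\lambda=p/\bar p$, so that $\lambda_s=1$. If $\lambda\le2$, let $S=\emptyset$ and $t=2$. Otherwise there is a gap of width more than $1+3\xi$ with $1\le t_0\le2$; let $S$ be its upper set and $t=t_0$. By Lemma~\ref{lem:cut} and~\eqref{eq:over},
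\[
\omega(S)+\sum_{e\in A\text{ leaving }S}\bigl(a_e(p)-t\,a_e(\bar p)\bigr)\le2\kappa+\delta\le2\delta,
\]
and all terms on the left are nonnegative.

Let $\omega_v>3\delta$. Then $v\notin S$ and $\lambda_v\le2$. If the cap arc of $v$ carried flow, then $w_vp_v\ge c_v/2$, and so $w_v\bar p_v\ge c_v/4$. Otherwise $v\notin X$ and $3\delta<\omega_v\le2\delta+2\sum_{e\text{ into }v}a_e(\bar p)$. Both claims follow.
\end{proof}

\begin{lemma}\label{lem:rough}
The vector $\hat p$ can be computed with $\tO(N^{3.5})$ operations on numbers of polynomial length.
\end{lemma}
\begin{proof}
Let $\kappa_j=N^{-68j}$ and $J=\lceil\log_2N\rceil+1$. In a rough solution with $\norm z=O(N^2\kappa_{j+1})$, every node of load at least $\kappa_j/4$ is heavy.

A \emph{round} runs the explorations $(s,\kappa_j)$ for all $s$ and $1\le j\le J$ side by side. At time $k=1,2,\dots,\lfloor\sqrt N\rfloor$, each running exploration with $|X|=k$ takes one step. If one of them finishes with at least $k/2$ heavy nodes, we merge along its heavy arcs and end the round. This removes at least $k/4$ nodes and costs $\tO(Nk^4+N^2k^2)\le\tO(kN^{2.5})$.

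If this never happens, we apply Lemma~\ref{lem:small} to the whole network with $\zeta=\kappa_{J+1}$, and merge along the heavy arcs of the result $\bar p$. We claim that $\bar p$ has at least $\sqrt N$ heavy nodes. Let $s$ maximize $w_s\bar p_s$, and scale this value to one. By Lemma~\ref{lem:explore}, no exploration from $s$ gave up. Suppose that all of them finished, with sets $X_1,\dots,X_J$. Then $|X_{j+1}|\le2|X_j|$ for some $j$. By Lemma~\ref{lem:explore}, all nodes of $X_j$ are heavy in the result of exploration $j+1$, so the round would have ended. Hence some exploration from $s$ reached $|X|>\sqrt N$. By the same lemma, all its nodes are heavy in $\bar p$.

In both cases we pay $\tO(N^{2.5})$ per removed node.

It remains to control the numbers. Let $B$ be the largest bit length in the input. By repeated squaring we test whether $B>2^{N\log^2N}$. If so, no rounding is needed: a round multiplies lengths by $N^{O(1)}$, and $N^{O(N)}B\le B^2$. Otherwise we merge one pair $u,v$ at a time, and first round $p_v/p_u$ up to a number $r$ with $O(\log N)$ significant bits. By Lemma~\ref{lem:exist} the exponent of $r$ is polynomially bounded, so rounding takes $O(\log(NB))=\tO(N)$ operations. If $r\Gamma_{vu}>1$, we use $r=1/\Gamma_{vu}$ instead and also merge the path from $v$ to $u$, whose ratios are now forced. We replace each $p_x$ by $\max(p_x,\Gamma_{vx}rp_u)$, which keeps $p$ feasible and changes it by a factor at most $1+\xi$. Each merged class is then spanned by a tree whose ratios are rounded numbers or input utilities. So all lengths stay polynomial.

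By Lemma~\ref{lem:heavy}, each ratio that we choose is off by a factor at most $(1+\xi)^{2N}$. By Lemmas~\ref{lem:exist} and~\ref{lem:merge}, a feasible vector of the last network is within a factor $(1+\xi)^{O(N^2)}\le1+\eta/3$ of an equilibrium of the input.
\end{proof}

\subsubsection{Solving a Sparse Subnetwork}\label{sec:solve}

Fix a phase of Algorithm~\ref{alg}, and let $\Delta=Z(p^*)$ in the current network. The algorithm does not know $\Delta$. Call an endowment arc \emph{internal} if it lies within a strong component of $(V,A)$. Once per phase we compute a positive vector $\pi$ for which $a(\pi)$ is a circulation on the internal arcs. This amounts to inverting a nonsingular M-matrix for each component, and block elimination with fast matrix multiplication~\cite{CW} does it in $O(N^{2.5})$ operations.

Let $D'\subseteq D$ contain the hub arcs, and let $r=|D'|+N$. In this subsection, feasibility and tightness refer to $D'$ only. Our goal is the following lemma.

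\begin{lemma}\label{lem:solve}
$\Solve(D')$ computes a $(\Delta/N^9)$-solution of $(V,A,D')$ with $(Nr)^{1+o(1)}$ operations.
\end{lemma}

The procedure first finds the right scale of money. This plays the role of the price boost in~\cite{GV}.

\begin{lemma}\label{lem:boost}
A feasible $q$ with $Z(q)=O(N^6\Delta)$ can be computed with $\tO(Nr)$ operations.
\end{lemma}
\begin{proof}
For a vector $p$ write $\lambda=p/\pi$, and let $\dev_e(p)=1-\min(\lambda_u/\lambda_v,\lambda_v/\lambda_u)$ for $e=(u,v)$. This quantity is subadditive along paths. By~\eqref{eq:scale}, the internal arcs give $v$ the surplus $\sum_{e=(u,v)}a_e(p)(1-\lambda_v/\lambda_u)$. Hence
\begin{equation}\label{eq:dev}
Z(p)\le\sum_{e\text{ internal}}a_e(p)\dev_e(p)+\sum_{e\text{ not internal}}a_e(p).
\end{equation}
An arc that is not internal enters a set that no endowment arc leaves, so $a_e(p^*)\le\Delta$. Thus the internal arcs alone have $\norm z=O(N^2\Delta)$ at $p^*$. Apply Lemma~\ref{lem:cut} to these arcs and the pairs $(\pi,0)$ and $(p^*,0)$, with $t=\lambda_v$. This gives $\dev_e(p^*)=O(N^2\Delta)/a_e(\hat p)$ for every internal arc.

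Take a maximum spanning forest of the internal arcs under the weights $a(\hat p)$. Starting from $D'$, we add a constraint $\dev_e\le\tau_e$ for each forest arc $e$, in order of decreasing weight. Such a constraint is a pair of purchase arcs. To choose $\tau_e$, compute the paths of largest gain between the ends of $e$ in both directions, in terms of $\lambda$. If neither gain exceeds one, let $\tau_e=0$. Otherwise exactly one does. Let $G$ be the gain of this path with all its factors $1-\tau_{e'}$ replaced by one, and let $\tau_e=1-1/G$. The system stays feasible.

Since $p^*$ satisfies $D'$, we have $1/G\ge\prod_{e'}(1-\dev_{e'}(p^*))$, where $e'$ ranges over $e$ and the forest arcs on the path. None of them is lighter than $e$, so $\tau_e=O(N^3\Delta)/a_e(\hat p)$. Let $q$ solve the final system. By maximality of the forest, $\dev_e(q)=O(N^4\Delta)/a_e(\hat p)$ for all internal arcs, and~\eqref{eq:dev} gives the bound. We use one run of Bellman--Ford. After that, $O(1)$ runs of Dijkstra's algorithm per forest arc find the paths and maintain a feasible vector.
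\end{proof}

If $Z(q)=0$ we return $(q,0)$. Otherwise we change units so that $q=\one$ and $Z(\one)=1$.

\paragraph*{Scales and Clusters:}
At scale $\varepsilon$, an endowment arc is \emph{strong} if $\varepsilon w_e\ge P$, \emph{weak} if $\varepsilon w_e\le1/P$, and \emph{medium} otherwise. The \emph{clusters} are the undirected components of the strong arcs. We maintain a vector $p$ that is constant on each cluster, has $Z(p)=O(N^3)$, and admits a flow $f$ such that
\begin{equation}\label{eq:inv}
(p,f)\text{ is $\varepsilon$-tight}\quad\text{and}\quad z(S)\le\varepsilon\,w(\partial S)+\delta\ \text{ for all }S\subseteq V.
\end{equation}
We start with $p=\one$, $\varepsilon=\eta$ and $\delta=0$. A flow on the hub arcs shows~\eqref{eq:inv}.

Let $F$ be a maximum spanning forest of $A$ under the weights $w$. If $F$ has a medium arc, we take a \emph{balancing step} and put $\alpha=P/\varepsilon$. Otherwise all arcs between clusters are weak. We then take a \emph{routing step}, and $\alpha$ is the least weight of a strong arc of $F$, or $\infty$ if there is none. Either step produces a vector $p'=p\,(1\pm O(N\varepsilon))$ that is constant on each cluster and admits a flow $f'$ such that
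\begin{equation}\label{eq:goal}
(p',f')\text{ is $(1/\alpha)$-tight}\quad\text{and}\quad z'(S)\le\delta':=\delta+O(N^3/P)\ \text{ for all unions $S$ of clusters}.
\end{equation}
If $\alpha=\infty$, this is a $\delta'$-solution and we stop. Otherwise we continue at the scale $P/(2\alpha)\le\varepsilon/2$.

Each arc is medium in $O(\log N)$ steps, and after each routing step but the last an arc of $F$ ceases to be strong. So there are $O(N\log N)$ steps, and always $\delta=O(N^4\log N/P)$. From scale $\varepsilon$ on, prices change by a factor $1\pm O(N\varepsilon)$ in total. In particular $p=1\pm O(N\eta)$ throughout.

\begin{lemma}\label{lem:inv}
If~\eqref{eq:goal} holds, then $p'$ satisfies the invariant at scale $P/(2\alpha)$ with error $\delta'$.
\end{lemma}
\begin{proof}
Compare $(\one,0)$ with $(p',f')$. Since $\one$ is feasible, Lemma~\ref{lem:cut} applies to each gap of width more than $1+1/\alpha$. With $t$ the midpoint, it gives $w(\partial S)(t_1-t_0)\le6$. Arcs between clusters have $w_e<\alpha$, so at a narrower gap $w_e(t_1-t_0)\le2$. Hence $w_e|p'_u-p'_v|\le6N$ for every endowment arc, and $Z(p')=O(N^3)$ by~\eqref{eq:scale}.

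We may take $f'$ to be supported on a forest over the clusters. Its total is then $O(N^4)$, so $z'(S)=O(N^4)\le P/2$ for every $S$. A set that splits a cluster has $w(\partial S)\ge\alpha$, which gives~\eqref{eq:inv} for it.
\end{proof}

Both steps need the surpluses $z(p,0)$ of the clusters, and we cannot afford to scan $A$ each time. When an arc becomes weak, we freeze its value $a_e(p)$ and add it to totals kept at its ends. This value stays correct up to $O(N/P)$. By scanning only the medium arcs, we obtain a vector $d$ on the clusters with $O(\log N)$-bit entries and $\norm{d-z(p,0)}_1=O(N^3/P)$. Over all steps this costs $\tO(N^2)$. Within a step we treat each cluster as one node.

\paragraph*{Balancing Steps:}
Give each medium arc between clusters the weight $c_e\approx\varepsilon w_e$, rounded to a multiple of $P^{-3}$. Let these arcs touch $\nu$ clusters. Since $Z(\one)=1$ and only weak arcs are missing, the total imbalance of $c$ is $O(N^2/P)$. Add at most $\nu$ arcs of this total weight to make $c$ Eulerian, and let $L$ be its Laplacian. Put $M=L+I/P$ and $R=10N$. For $\norm x_\infty\le R$,
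\begin{equation}\label{eq:lin}
\norm{z(p+\varepsilon x,0)-(d-Mx)}_1=O(N^3/P).
\end{equation}
Let $\ell_e$ be $\min(\sigma_e(p)/\varepsilon,3R)$, rounded up to a multiple of $P^{-2}$, and let
\[
Q=\{x:\norm x_\infty\le R,\ x_u-x_v\le\ell_e\text{ for all }e=(u,v)\in D'\}.
\]
Since $\one$ is feasible and $\sigma\ge\ln(1+\sigma)$, no cycle has negative length. Also $\ell_e\ge-1$. So shortest-path potentials lie in $Q$. Let $x^\circ$ be the point of $Q$ whose normal cone contains $d-Mx^\circ$. It is unique because $x^TMx>0$ for $x\ne0$. The step returns $p'=p+\varepsilon x$ for some $x$ with $\norm{x-x^\circ}_\infty\le P^{-3}$.

\begin{lemma}\label{lem:balance}
A balancing step achieves~\eqref{eq:goal}. All balancing steps together take $(Nr)^{1+o(1)}$ operations.
\end{lemma}
\begin{proof}
The multipliers at $x^\circ$ form a flow $f'$ on arcs with $x^\circ_u-x^\circ_v=\ell_e$. Let $g$ be $d-Mx^\circ$ plus the net inflow of $f'$. Then $g_v>0$ only if $x_v^\circ=R$, and $g_v<0$ only if $x_v^\circ=-R$. An arc whose length was not truncated has $\sigma_e(p')=\sigma_e(p)+\varepsilon(x_v-x_u)\pm O(N^2\eta\varepsilon)$. The other arcs stay satisfied and carry no flow. So $(p',f')$ is $(\varepsilon/P)$-tight.

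Some open interval of length $5$ in $(0,R)$ contains no value of $x^\circ$. Let $S$ be the set of clusters above it. Since $c$ is Eulerian, $(Mx^\circ)(S)\ge\frac52c(\partial S)$. The flow $f'$ does not enter $S$, because $\ell_e\ge-1$. The flow $f$ of~\eqref{eq:inv} does not leave $S$, because its arcs have $\ell_e\le1$. Therefore $d(S)\le c(\partial S)+\delta+O(N^3/P)$, and $g(S)\le\delta+O(N^3/P)$. This bounds the sum of the positive entries of $g$. The negative entries are symmetric, and~\eqref{eq:lin} gives~\eqref{eq:goal}.

We compute $x$ by three nested iterations. All of them converge geometrically in norms that agree up to $N^{O(1)}$, so polynomially small errors in the inner ones are harmless.

\emph{Sparsification.} Let $\tilde M=\tilde L+I/P$, with $\tilde L$ from Fact~\ref{fact}(c). Given $x$, let $x'$ solve the problem on $Q$ with $\tilde M$ and $d'=d-(L-\tilde L)x$ in place of $M$ and $d$. Adding the normal cone inequalities of $x'$ and $x^\circ$ gives
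\[
(x'-x^\circ)^T\tilde M(x'-x^\circ)\le|(x'-x^\circ)^T(L-\tilde L)(x-x^\circ)|.
\]
So the distance to $x^\circ$ shrinks by a factor $3$ in the norm $(y^TMy)^{1/2}$.

\emph{Extragradient.} To find $x'$, use the norm $|y|=(y^T\tilde My)^{1/2}$. For the Laplacian $C$ of a simple directed cycle,
\[
|x^TCy|\le\sum_{(u,v)}|x_u-x_v|\cdot\sum_{(u,v)}|y_u-y_v|\le2\nu\sqrt{x^TCx\cdot y^TCy}.
\]
Decomposing $\tilde L$ into cycles gives $|x^T\tilde My|\le\beta|x||y|$ with $\beta=2\nu+1$. Write $\Pi_x(y)$ for the minimizer of $(\tilde My-d')^Th+\beta|h-x|^2$ over $h\in Q$. The extragradient method~\cite{Korpelevich} takes $y=\Pi_x(x)$ and $x^+=\Pi_x(y)$. The optimality conditions of $y$, $x^+$ and $x'$ give the standard estimate
\[
|x^+-x'|^2\le|x-x'|^2-\tfrac34|x-y|^2-\tfrac1\beta|y-x'|^2\le\bigl(1-\tfrac1{2\beta}\bigr)|x-x'|^2 .
\]
So $\tO(\nu)$ evaluations of $\Pi$ suffice.

\emph{Flows.} The Lagrangian dual of one evaluation is a flow problem with $\tO(r)$ arcs and an extra ground node. It has an arc of linear cost for each constraint, and an edge of quadratic cost for each square in $|h|^2$. The optimal flows on the ground edges are proportional to the optimal $h$. By strong convexity, a flow of nearly optimal cost therefore gives $h$. All flows can be bounded by $N^{O(1)}$. Given a flow, expand the cost around it, and replace the square $t^2$ of each change by its linear interpolation at $0,\pm\theta,\pm2\theta,\pm4\theta,\dots$, for a polynomially small $\theta$. The interpolation lies between $t^2$ and $2t^2+\theta^2$. Going half way to the optimum shows that one application of Fact~\ref{fact}(a) halves the excess cost, up to a negligible term. So an evaluation costs $r^{1+o(1)}$.

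By maximality of $F$, each of the $\nu$ clusters touches a medium arc of $F$. Hence the values of $\nu$ sum to $\tO(N)$ over all steps. The sparsifiers cost $\tO(N^2)$ in total.
\end{proof}

\paragraph*{Routing Steps:}
All arcs between clusters are now weak. By~\eqref{eq:inv}, one maximum flow computation with supplies $d$ gives a flow $f$ on arcs of slack at most $\varepsilon$ that leaves a surplus of at most $\delta+O(N^3/P)$ on the clusters. Call a flow \emph{admissible} if it has the same net inflow as $f$ at every cluster. Changing prices by a factor $1\pm O(N\varepsilon)$ changes the surpluses by $O(N^3/P)$. So it suffices to find a $(1/\alpha)$-tight pair in this range with an admissible flow.

This is a minimum-cost flow problem, but its costs may have arbitrarily many scales. We keep a $\theta$-tight pair $(p,f)$ with $f$ admissible, starting with $\theta=\varepsilon$. While $\theta>1/\alpha$, we perform the following \emph{iteration}.
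\begin{enumerate}
\item Let $H$ be the set of arcs of slack at most $N^2\theta$, viewed as an undirected multigraph on the clusters. Sample a uniformly random maximal forest $T$ of $H$.
\item Let $p^T$ make $T$ tight and agree with $p$ on one cluster in each component. Let $\rho(T)$ be the least number such that $p^T$ is $\rho(T)$-tight on $H$ with some admissible flow on $H$. Find it by binary search over the absolute slacks, using maximum flows. If $\rho(T)<\theta$, put $(\bar p,\rho)=(p^T,\rho(T))$. Otherwise put $(\bar p,\rho)=(p,\theta)$.
\item Turn $\bar p$ into a pair $(p',f')$ that is $(\rho/P)$-tight on $H$, with $f'$ admissible.
\item Move $p'$ to within a factor $1\pm O(N\theta)$ of $p$, and continue with $(p',f')$ and $\theta'=\rho/P$.
\end{enumerate}

Item 3 is void if $\rho=0$, and otherwise it is ordinary cost scaling. Give $e\in H$ the cost $\min(\sigma_e(\bar p)/\rho,3N)$, rounded up to a multiple of $P^{-2}$. As before there is no negative cycle. Compute an admissible flow $f'$ of minimum cost and optimal potentials $x=O(N^2)$, and put $p'=\bar p\,(1+\rho x)$. The difference between $f'$ and the $\rho$-tight flow decomposes into cycles of nonpositive cost whose residual arcs each cost at least $-1$. So $f'$ uses no arc with truncated cost, and $(p',f')$ is $(\rho/P)$-tight on $H$.

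For item 4, note that $p'/p=1\pm O(N^3\theta)$, and consider its gaps of width more than $1+4\theta$. At such a gap $f$ does not leave the upper set and $f'$ does not enter it. Both flows are admissible, so neither crosses the gap at all. Multiply the blocks between these gaps by numbers $1+j\theta/2$, with integers $j$, so that each of these widths falls into $[1+2\theta,1+4\theta]$ and the least value of $p'/p$ is $1\pm\theta$. Slacks within a block do not change, arcs going down gain slack, and arcs going up are satisfied because $(1-\theta)(1+2\theta)\ge1$. Now $p'/p=1\pm O(N\theta)$, so the arcs outside $H$ are satisfied too.

\begin{lemma}\label{lem:route}
All routing steps together have $O(N\log N)$ iterations.
\end{lemma}
\begin{proof}
In each routing step, at most one iteration starts with $\theta<P/\alpha$, and we disregard it. From each remaining iteration to the next, $\theta$ drops by a factor of at least two, also across steps. After the start of such an iteration, prices change by a factor $1\pm O(N\theta)$ in total. An arc outside $H$ therefore keeps a slack above $N^2\theta/2$, so the set $H$ only shrinks.

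Let $\Phi$ be the binary logarithm of the number of maximal forests of $H$. Initially $\Phi=O(N\log N)$. Deleting arcs does not increase $\Phi$. Splitting a cluster in two increases it by $O(\log N)$, because a maximal forest after the split is one from before plus at most one arc. There are fewer than $N$ splits. The number of components of $H$ never decreases, so it increases fewer than $N$ times.

Consider an iteration that is followed by another one in the same step, whose graph $H'$ has the same components as $H$. Every maximal forest $T'$ of $H'$ is a maximal forest of $H$. Its arcs have absolute slack at most $N^2\theta'$ at the new prices. So $(p^{T'},f')$ is $O(N^3\theta')$-tight on $H$, and
\[
\rho(T')=O(N^3\rho/P)<\rho\le\rho(T),
\]
where both $\rho(T')$ and $\rho(T)$ refer to $H$. Thus only forests that are strictly better than $T$ survive.

Call an iteration \emph{lucky} if at most half of the maximal forests are strictly better than $T$. Given the past, this has probability at least $1/2-o(1)$. Apart from $O(N)$ exceptions, a lucky iteration lowers $\Phi$ by at least one. So there are $O(N\log N)$ lucky iterations, and a Chernoff bound finishes the proof.
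\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:solve}]
An iteration of a routing step costs $r^{1+o(1)}$ by Fact~\ref{fact}(a) and (d). The operation count now follows from Lemmas~\ref{lem:boost}, \ref{lem:balance} and~\ref{lem:route}. In the original units, the final surplus is $O(N^4\log N/P)\cdot O(N^6\Delta)\le\Delta/N^9$.
\end{proof}

\subsubsection{Sampling the Purchase Arcs}

The next lemma is Clarkson's reweighting argument~\cite{Clarkson}. It applies to any system $E$ of $O(N^2)$ constraints $p_v\ge\gamma p_u$.

\begin{lemma}\label{lem:cover}
Suppose that a procedure returns a solution of any given subsystem of $E$. Then a $k$-cover of $E$ can be built from $\tO(k)$ calls on subsystems of size $\tO(kN)$, with $\tO(kN^2)$ further operations.
\end{lemma}
\begin{proof}
Give every constraint weight one, and repeat the following $R=\lceil16k\log_2|E|\rceil$ times. Sample $\Theta(kN\log N)$ constraints by weight, call the procedure, and double the weights of the constraints that its output violates.

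The constraints define an arrangement of hyperplanes, so only $N^{O(N)}$ sets occur as the set of violated constraints. By a union bound, the sample meets each such set that has more than a $1/(8k)$ fraction of the weight. So the output violates at most this fraction, however it is chosen. The final total weight is at most $|E|e^{R/8k}$. Hence each constraint is doubled at most $\log_2|E|+R/(8k\ln2)\le R/(4k)$ times.
\end{proof}

Solving such a system is a shortest path problem with real lengths. The bound in the next lemma is known for this problem~\cite{LLRZ}, and so are better ones~\cite{HLLZ}. We include a short proof because our lengths are multiplied rather than added, and we must control the size of the numbers.

\begin{lemma}\label{lem:sssp}
If $E$ is solvable, a solution can be found with $\tO(N^{2.5})$ operations. All labels and keys in this computation are products of polynomially many gains and their inverses.
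\end{lemma}
\begin{proof}
Given a $k$-cover of $E$, we find the least solution $p\ge\one$ of any subsystem $E'$ as follows. Start with all labels equal to one. In each of $O((N/k)\log N)$ passes, pick a random member of the cover. Using it as a potential, update the labels by Dijkstra's algorithm on the arcs of $E'$ that it satisfies. An optimal path splits into at most $\lceil N/k\rceil$ pieces of at most $k$ arcs, and each pass completes the next piece with probability at least $3/4$. This costs $\tO((N/k)(|E'|+N))$.

By Lemma~\ref{lem:cover}, Bellman--Ford gives a $1$-cover with $\tO(N^2)$ operations, and a $k$-cover gives a $2k$-cover with $\tO(kN^2)$ operations. Continue until $k\approx\sqrt N$, and then take $E'=E$.
\end{proof}

\paragraph*{The Procedure \Repair:}
Given an output $(p,f)$ of \Solve, let $\tau=Z(p)/N^8$. We use Lemma~\ref{lem:sssp} to look for a vector $p'=\mu p$ such that
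\begin{itemize}
\item $p'$ satisfies all arcs of $D$, and the arcs with $f_e>\tau$ are tight;
\item $\mu_u/\mu_v$ and $\mu_v/\mu_u$ are at most $1+\tau/a_e(p)$ for every $e=(u,v)\in A$.
\end{itemize}
We put $f'_e=\mu_uf_e$ on the arcs $e=(u,v)$ with $f_e>\tau$, and $f'_e=0$ elsewhere. Finally we test whether $(p',f')$ is sharp.

Let $f^*$ be an equilibrium flow for $p^*$ in the current network whose support is a forest, and let
\[
K=\{e:f_e^*>\Delta/N^{10}\}.
\]

\begin{lemma}\label{lem:repair}
If an output $(p,f)$ of \Solve\ satisfies the arcs of $K$, then \Repair\ returns a sharp pair. The output of $\Solve(D)$ is itself sharp.
\end{lemma}
\begin{proof}
Restricting $f^*$ to $K$ creates a surplus of at most $\delta=\Delta/N^9$. So Lemma~\ref{lem:close} applies to this pair and $(p,f)$, in either order. It gives $Z(p)\ge\Delta/3$, which proves the second claim and shows $\tau\ge6\delta$. It also shows that $p^*$ solves the system of \Repair.

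For any solution of this system, $\mu$ is constant along the arcs with $f_e>\tau$. By~\eqref{eq:scale}, we get $\norm{z(p',f')}=O(N^2\tau)=O(Z(p)/N^6)$ and $Z(p')\ge Z(p)/3$.
\end{proof}

\begin{lemma}\label{lem:phase}
A phase takes $(|K|+1)\,N^{2.5+o(1)}$ operations.
\end{lemma}
\begin{proof}
We add the hub arcs to every sample. By Lemmas~\ref{lem:solve}, \ref{lem:cover} and~\ref{lem:sssp}, the pass for one $k\le\sqrt N$ costs $k^2N^{2+o(1)}+\tO(N^{2.5})\le kN^{2.5+o(1)}$. By Lemma~\ref{lem:repair}, it succeeds once $k\ge|K|$. So $\Solve(D)$, which costs $N^{3+o(1)}$, is called only if $|K|>\sqrt N/2$.
\end{proof}

\subsubsection{Charging the Phases to the Merges}

\begin{lemma}\label{lem:amort}
All merges in the phases use the ratios of $p^*$. There are at most $N$ phases, and the sum of $|K|$ over all phases is $O(N\log N)$.
\end{lemma}
\begin{proof}
Let $(p,f)$ be the sharp pair of a phase and $\delta=\norm{z(p,f)}$. Arcs with $f_e>\delta$ are tight at $p^*$ by Lemma~\ref{lem:close}(b). A cycle of tight arcs has gain one, and a cycle of gain one is tight at every feasible vector. This proves the first claim. It also shows that no cycle of gain one remains after the phase.

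Before the merges, Lemma~\ref{lem:close}(a) gives $Z(p)\le2\Delta+O(N^2\delta)$, and so $\delta\le3\Delta/N^5$. After them, $(p,0)$ is an $O(N^2\delta)$-solution. By the same lemma, the new value of $Z(p^*)$ is $O(N^4\delta)\le\Delta/2$. So each phase but the last halves $\Delta$ and removes a node. In the last phase $\Delta=0$.

Fix a phase with its $\Delta$, $f^*$ and $K$. Look at the network $\lceil10\log_2N\rceil$ phases later, or at the last network if the algorithm stops earlier. There $Z(p^*)\le\Delta/N^{10}$. The image of $f^*$ is an equilibrium flow without directed cycles, so it is at most $Z(p^*)$ on every arc. Hence the ends of every arc of $K$ have been merged. Since $K$ is a forest, at least $|K|$ nodes have disappeared. Each node is counted for $O(\log N)$ phases.
\end{proof}

\subsection{Summary}

\begin{theorem}\label{thm:main}
An exact equilibrium of a general linear Arrow-Debreu market with $n$ agents and $m$ goods can be computed by a Las Vegas algorithm with an expected number of $(n+m)^{3.5+o(1)}$ arithmetic operations and comparisons. The length of all numbers is polynomial in the input length.
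\end{theorem}
\begin{proof}
Algorithm~\ref{alg} stops with a feasible $p$ that has $Z(p)=0$. So $(p,0)$ is an equilibrium of the merged network, also without the hub arcs. By Lemma~\ref{lem:amort} and Lemma~\ref{lem:merge} with $\beta=1$, it expands to equilibrium prices of the market. One maximum flow computation with $O(N^3)$ operations finds the money flow and verifies the answer.

The operation count follows from Lemmas~\ref{lem:rough}, \ref{lem:phase} and~\ref{lem:amort}. We cut off every subroutine at its stated bound, and restart if the run does not produce a verified equilibrium. Each run succeeds with high probability.

Now consider the length of the numbers. For $\hat p$ see Lemma~\ref{lem:rough}. The phases merge only along tight arcs, so the gains and weights of every current network are products, or sums of products, of $O(N)$ input and hub numbers. No other numbers pass from one phase to the next. Within a phase, $\pi$ solves a linear system, and each $\tau_e$ is given by a simple path and does not involve the other $\tau_{e'}$. So $q$ has polynomial length. Each $\rho(T)$ is determined by the gains on one cycle. Each scale $\varepsilon$ or $\theta$ is $\eta$, some $1/w_e$ or some $\rho(T)$, times powers of $2$ and $P$ with polynomially bounded exponents. Every price update in \Solve\ multiplies one earlier price by, or adds to it, a number of polynomial length that is bounded independently of the earlier prices. So the lengths grow only additively. For \Repair\ see Lemma~\ref{lem:sssp}.
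\end{proof}

The factor $N^{o(1)}$ is polylogarithmic except for Fact~\ref{fact}(a). With the near-linear minimum-cost flow algorithm of the recent preprint~\cite{NearLinear}, the bound becomes $\tO(N^{3.5})$. The natural target is $\tO(N^3)$, which is Orlin's bound~\cite{Orlin} for the dense transportation problem. We do not reach it: Lemmas~\ref{lem:rough} and~\ref{lem:phase} each lose a factor $\sqrt N$. We also leave open whether the bound of Theorem~\ref{thm:main} can be achieved deterministically.

\end{document}
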